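\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
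\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{The twisted additive divisor problem in the Burgess range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give an asymptotic formula with a power saving for
$$\sum_{n\le X}\frac{\sigma_{2u}(n,\chi)\sigma_{2v}(n+k,\psi)}{n^{u+v}},$$
where $\chi,\psi$ are nontrivial characters modulo a large prime $N$, as soon as $X\ge N^{1/2+\eps}$. We also show that $\sigma_0(n)\sigma_0(n+k)$ is orthogonal to nontrivial Dirichlet characters, to Kloosterman sums, and to every non-exceptional trace function modulo $N$ as soon as $X\ge N^{1+\eps}$. For this second problem the known spectral estimates require $X\ge N^{2+\eps}$, even under Selberg's eigenvalue conjecture. Both results come from a version of Burgess's method for matrices of fixed determinant.
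\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\noindent
For a Dirichlet character $\chi$, a complex number $s$ and a nonzero integer $n$, put
$$\sigma_s(n,\chi)\coloneqq\sum_{d\mid n,\ d>0}\chi(d)d^s,\qquad \sigma_s(n)\coloneqq\sum_{d\mid n,\ d>0}d^s,$$
and let both functions vanish at $n=0$.

\begin{theorem}\label{thm1}
For any
\begin{itemize}
\item nonzero integer $k$ and real $\eps>0$,
\item complex numbers $u,v$ with $|\Re(u)|+|\Re(v)|<\frac12$,
\item prime $N$ and nontrivial Dirichlet characters $\chi,\psi$ mod $N$,
\item $X$ with $N^{\frac12+\eps}\le X\le N^{\frac1\eps}$,
\end{itemize}
we have
\begin{align*}
\sum_{1\le n\le X}\frac{\sigma_{2u}(n,\chi)\sigma_{2v}(n+k,\psi)}{n^{u+v}}
=\frac{L(1-2u,\chi)L(1-2v,\psi)}{L(2-2u-2v,\chi\psi)}\,\sigma_{-1+2u+2v}(k,\chi\psi)\frac{X^{1-u-v}}{1-u-v}&\\
+\ \cO\!\left(X^{1+|\Re(u)|+|\Re(v)|}N^{-\delta}\right)&.
\end{align*}
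Here $\delta>0$ depends only on $\eps$, and the implied constant only on $k,u,v,\eps$.
\end{theorem}

\noindent
Our second theorem allows a general algebraic twist. We call a trace function mod $N$ \emph{exceptional} if it is proportional to $\chi(n-n_0)e(P(n)/N)$ for a polynomial $P$ and a possibly trivial character $\chi$. Precise definitions are in Section \ref{sec:trace}.

\begin{theorem}\label{thm2}
For any
\begin{itemize}
\item nonzero integer $k$, real $\eps>0$ and complex numbers $u,v$,
\item prime $N$,
\item function $K$ which is either a nontrivial Dirichlet character mod $N$, or an irreducible non-exceptional trace function mod $N$ of conductor at most $\fc$,
\item $X$ with $N^{1+\eps}\le X\le N^{\frac1\eps}$,
\end{itemize}
we have
$$\sum_{1\le n\le X}\frac{\sigma_{2u}(n)\sigma_{2v}(n+k)}{n^{u+v}}K(n)\ll X^{1+|\Re(u)|+|\Re(v)|}N^{-\delta}.$$
Here $\delta>0$ depends only on $\eps$, and the implied constant only on $k,u,v,\eps,\fc$.
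\end{theorem}

\noindent
The main term of Theorem \ref{thm1} dominates whenever $\Re(u),\Re(v)\le0$, by Siegel's theorem and the classical lower bounds for $L$-functions on $\Re(s)\ge1$. For example, let $r(n)=\sigma_0(n,\chi)$ count ideals of norm $n$ in the quadratic field of discriminant $\pm N$. Then, for fixed $k\ge1$,
$$\sum_{n\le X}r(n)r(n+k)\sim\frac6{\pi^2}\,\sigma_{-1}(k)L(1,\chi)^2X$$
already for $X=N^{1/2+\eps}$, just beyond the Minkowski bound. Theorem \ref{thm2} applies to hyper-Kloosterman sums, to symmetric powers of Kloosterman sums, to $e(\bar n/N)$, and to $\chi(f(n))$ for squarefree polynomials $f$ of bounded degree at least $2$. It needs no computation of monodromy groups.

\medskip\noindent
The sum $\sum_{n\le X}\sigma_0(n)\sigma_0(n+k)$ is the subject of the \emph{additive divisor problem}. Spectral theory evaluates it with an error of $\cO(X^{2/3+\eps})$ \cite{DI,VT,Mot}. Cowan \cite{Cow} treated the sum in Theorem \ref{thm1} spectrally, for fixed $N$ and even characters with $\chi\psi$ nontrivial. His formula has a second main term, which carries a ratio of Gauss sums of modulus $N^{-1/2}$ and is absorbed by our error term.

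\medskip\noindent
Applications to $L$-functions call for uniformity in the modulus. Topacogullari \cite{Top} obtained such uniformity for character twists. The strongest general result we know of is due to Grimmelt and Merikoski \cite[Thm.\ 1.2]{GM}. For any bounded function $K$ of period $N$, they evaluate a smoothed form of $\sum_{n\le X}\sigma_0(n)\sigma_0(n+k)K(n)$ with an error of
$$\cO\!\left(X^{\frac12+\eps}N(X/N)^\theta\right),\qquad\theta=\tfrac7{64}.$$
This is nontrivial for $N\le X^{25/57-\eps}$, and Selberg's conjecture would extend it to $N\le X^{1/2-\eps}$. The limit reflects the number of terms in the spectral expansion, about $N^2$, among which no cancellation is exploited. For Theorem \ref{thm1} there are about $N$ terms, and the same reasoning suggests a limit of $N\le X^{1-\eps}$. Theorems \ref{thm2} and \ref{thm1} double these two exponents.

\medskip\noindent
The threshold $N^{1/2}$ in Theorem \ref{thm1} meets two classical barriers. Divisors of size $X^{1/2}$ then give character sums of length $N^{1/4}$, the limit of Burgess's bound. The divisors $n$ and $n+k$ themselves give $\sum_{n\le X}\chi(n)\psi(n+k)$ at the limit of the P\'olya--Vinogradov method.

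\medskip\noindent
The gain here is in the range, and the saving $\delta$ is small. We do not improve the error term for fixed $N$, and we make no progress towards its conjectured size $X^{1/2+\eps}$. The method does not apply to general cusp forms, and we leave open the exceptional trace functions other than Dirichlet characters.

\medskip\noindent
Both theorems concern sums over integer matrices $\gamma$ of determinant $k$. When one row or column is much longer than the other, the matrices fall into arithmetic progressions. There we use the shifts of Vinogradov and Burgess \cite{Bur}, as adapted to trace functions in \cite{FI,KMS,FKMS}. When the four entries have similar sizes no such progressions are available, and this case is the obstacle to a power saving.

\medskip\noindent
In that case we write $\gamma=\gamma_0\phi$, where $\phi\in\SL_2(\Z)$ is very small and records the Farey arc containing the slope of the top row of $\gamma$. The summand depends on $\gamma_0$ essentially through one point of $\F_N$ in Theorem \ref{thm1}, and one point of $\F_N^2$ in Theorem \ref{thm2}. A high moment shows that the sum over $\phi$ cancels for all but about $N^{1/2}$, respectively $N$, of these points. Since there are nearly $X$ matrices $\gamma_0$, this gives the two thresholds.

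\medskip\noindent
The use of a high moment against a very small set is modelled on Karatsuba's bound for double character sums \cite{Kar}. Factoring matrices to create bilinear forms is familiar from the work of Bourgain and Kontorovich \cite{BK}. For Theorem \ref{thm2} the moment requires square-root cancellation in two variables. We obtain it from Xu's stratification method \cite{Xu}, in the general form given by Fouvry, Kowalski, Michel and Sawin \cite{FKMS}. To apply it we prove that Farey matrices cannot concentrate on subvarieties mod $N$, with an exponent that does not depend on the degree (Lemma \ref{curves}).

\section{Background}
\subsection{Conventions}
The integer $k\ne0$ is fixed. Implied constants may depend on $k,u,v,\eps,\fc$ and on auxiliary fixed parameters such as $\eta,m,r,s$. We assume, as we may, that $N$ is large in terms of these. The letter $\delta$ denotes a positive number depending only on $\eps$ or $\eta$, which may change from line to line. All size parameters are $N^{\cO(1)}$, so divisor functions are $N^{o(1)}$.

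For a complex number $z$ we write $z^{(i)}=z$ if $i$ is odd and $z^{(i)}=\bar z$ if $i$ is even. Varieties are over $\overline\F_N$ and may be reducible. The degree of a variety is the sum of the degrees of its components.

\subsection{Character sums}
We use the bounds of Weil, P\'olya--Vinogradov and Burgess \cite[Ch.\ 11--12]{IK}.

\begin{lemma}\label{charsums}
Let $\chi_1,\dots,\chi_s$ be characters mod $N$ with $\chi_1$ nontrivial.
\begin{enumerate}
\item If $x_1\in\F_N$ differs from each of $x_2,\dots,x_s$, then $\sum_{x\in\F_N}\prod_i\chi_i(x-x_i)\ll N^{1/2}$.
\item The sum of $\chi_1$ over any interval is $\ll N^{1/2}\log N$.
\item If $H\ge N^{1/4+\eta}$, the sum of $\chi_1$ over any interval of length $\cO(H)$ is $\ll HN^{-\delta}$.
\end{enumerate}
\end{lemma}

\subsection{Trace functions}\label{sec:trace}
An \emph{irreducible trace function} mod $N$ is the trace function $K$ of a geometrically irreducible middle-extension $\ell$-adic sheaf $\cF$ on $\A^1/\F_N$ which is pure of weight $0$ on its lisse locus. We identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. The \emph{conductor} is the sum of the rank, the number of singularities and the Swan conductors \cite{FKM}. It bounds $|K|$. We call $K$ and $\cF$ \emph{exceptional} if $\cF$ is geometrically isomorphic to the tensor product of a translated Kummer sheaf and the Artin--Schreier sheaf of a polynomial, either of which may be trivial.

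\begin{definition}
A function is \emph{admissible} if it arises from an irreducible non-exceptional trace function of conductor $\cO(1)$ by setting to zero its values at $0$, at $-k$, and at the singularities. We use the same letter $K$ for the corresponding function on any finite extension of $\F_N$.
\end{definition}

Deligne's theorem \cite{Del} gives the following. Suppose a sheaf is lisse and pure of weight $0$ on an open subset of $\A^1/\F$, and has conductor $\cO(1)$. Then it is geometrically semisimple, and its geometric monodromy group has a semisimple Lie algebra. If it has no nonzero geometric invariants, the sum of its trace function is $\cO(|\F|^{1/2})$.

In higher dimension the conductor is replaced by the \emph{complexity} of \cite{QST}. Sheaves of bounded conductor have bounded complexity. Bounded complexity is preserved by tensor products, and by pullbacks and compactly supported pushforwards along maps of bounded degree.

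\begin{lemma}[{\cite[Thm.\ 2.4]{FKMS}, after \cite{Xu}}]\label{strat}
Let $M$ be an $\ell$-adic complex on $\A^s/\F_N$, mixed of integral weights and of complexity $\cO(1)$, with trace function $t_M$. Suppose that
$$\sum_{z\in\F^s}|t_M(z)|^{2m}\ll|\F|^{s+2m}$$
for every finite extension $\F/\F_N$. Then there is a variety $V\subset\A^s$ of codimension at least $m$ and degree $\cO(1)$ such that $t_M(z)\ll N$ for all $z\in\F_N^s$ outside $V$.
\end{lemma}

\noindent
In the cited theorem, $V$ is the stratum of weight at least $3$. Its dimension is at most $(s+2m)-3m$.

\subsection{Matrices of fixed determinant}
We write $\gamma=\smat abcd$ throughout, and similarly for $\gamma_0$ and $\gamma'$.

\begin{lemma}\label{count}
Let $A,B,C,D\ge1$. There are $\ll N^{o(1)}(AD+BC)$ integer matrices of determinant $k$ with $|a|\le A$, $|b|\le B$, $|c|\le C$, $|d|\le D$. Of these, $\cO(A+B+C+D)$ have a zero entry, and $\ll N^{o(1)}(1+BC/N)$ of the rest have $N\mid abcd$.
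\end{lemma}
\begin{proof}
If $b=0$ then $ad=k$ and only $c$ is free. The other zero entries are similar. Otherwise $n=bc$ determines the matrix in $N^{o(1)}$ ways, and $N\mid abcd$ means $N\mid n(n+k)$.
\end{proof}

\begin{lemma}\label{pairs}
Let $M\ge1$. Consider pairs $\gamma,\gamma'$ of integer matrices of determinant $k$, with entries at most $M$ in absolute value, such that $ab'\equiv a'b$ and $cd'\equiv c'd$ mod $N$. There are $\ll N^{o(1)}(M^2+M^4N^{-2})$ such pairs.
\end{lemma}
\begin{proof}
The matrix
$$\mu\coloneqq k\gamma'\gamma^{-1}=\begin{pmatrix}a'd-b'c&ab'-a'b\\c'd-cd'&ad'-bc'\end{pmatrix}$$
has determinant $k^2$, entries of size at most $2M^2$, and off-diagonal entries divisible by $N$. These entries determine the product of the diagonal ones, which is nonzero since $N\nmid k$. So there are $\ll N^{o(1)}(1+P/N)^2$ possible $\mu$ whose largest entry has size in $[P,2P)$.

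Given $\mu$, both columns of $\gamma$ lie in the convex body $\{\mathbf v:|\mathbf v|_\infty\le M,\ |\mu\mathbf v|_\infty\le|k|M\}$, which has area $\ll M^2/P$. The columns are independent. By Minkowski's second theorem there is therefore a basis of $\Z^2$ in which the lattice points of the body satisfy $|v_i|\le V_i$, with $V_1,V_2\ge1$ and $V_1V_2\ll M^2/P$. Lemma \ref{count} leaves $\ll N^{o(1)}M^2/P$ choices of $\gamma$. Now sum over dyadic $P\le2M^2$.
\end{proof}

\section{Farey factorization}

\begin{definition}
Let $A,B,C,D\ge1$. A \emph{block} $\cB$ is a nonempty set of the form
$$\{\gamma\in M_2(\Z):\ \det\gamma=k,\ \ a\in I_1,\ b\in I_2,\ c\in I_3,\ d\in I_4,\ \ bc\le X'\},$$
where $I_1,\dots,I_4$ are subintervals of $[A,2A),\dots,[D,2D)$ respectively. Its \emph{size} is $Z\coloneqq BC\asymp AD$.
\end{definition}

\noindent
Transposition, and interchanging the rows or the columns, take blocks to blocks of comparable size, possibly with $-k$ in place of $k$. A block has $\ll N^{o(1)}Z$ elements. Only $\ll N^{o(1)}(1+Z/N)$ of them have $N\mid abcd$, and in Sections \ref{sec:blocks} and \ref{sec:final} we add or remove such terms freely.

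\begin{definition}\label{Ddef}
Let $U\le N^{1/10}$ be a positive integer and let $2\le L\le U^{1/4}$. To consecutive Farey fractions $p/q<p'/q'$ of order $U$ in $[0,2]$ attach
$$\phi\coloneqq\begin{pmatrix}q&p\\q'&p'\end{pmatrix}\in\SL_2(\Z).$$
Let $\cD$ be the set of these matrices with $q,q'\ge U/L$. We identify $\phi\in\cD$ with the point
$$(\xi,\zeta)\coloneqq(-p'/p,\ -q'/q)\in\F_N^2.$$
\end{definition}

\noindent
The entries of $\phi\in\cD$ lie in $[1,2U]$ and its columns are primitive, so this identification is well defined and injective. Also $|\cD|\ll U^2$.

\begin{lemma}\label{factor}
Let $\cB$ be a block with $B\le A$ and $A,C\ge|k|U$. Put $A_0=3AL/U$ and $C_0=3CL/U$. Let $\cG$ be the set of integer matrices $\gamma_0$ of determinant $k$ with
$$1\le a_0\le A_0,\quad0\le b_0\le A_0,\quad a_0+b_0\ge A/U,\quad|c_0|,|d_0|\le C_0,\quad N\nmid b_0d_0,$$
and put $\cD(\gamma_0)=\{\phi\in\cD:\gamma_0\phi\in\cB\}$. Then for any bounded function $t$,
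$$\sum_{\gamma\in\cB}t(\gamma)=\sum_{\gamma_0\in\cG}\ \sum_{\phi\in\cD(\gamma_0)}t(\gamma_0\phi)+\cO\!\left(N^{o(1)}AC\left(\frac1L+\frac{L^2}N+\frac{LU}A+\frac{LU}C\right)\right).$$
Moreover, only $\cO(U^{16})$ different sets $\cD(\gamma_0)$ occur.
\end{lemma}
\begin{proof}
Each $\gamma\in\cB$ has $0<b/a<2$, so there is exactly one Farey arc with $p/q\le b/a<p'/q'$. Put $\gamma_0=\gamma\phi^{-1}$. The condition on the arc says exactly that $a_0=ap'-bq'\ge1$ and $b_0=bq-ap\ge0$. We have
$$a=a_0q+b_0q',\qquad ac_0=ca_0-kq',\qquad ad_0=cb_0+kq.$$
Hence $a_0+b_0\ge A/U$, and
$$a_0\le2A/q,\qquad b_0\le2A/q',\qquad|c_0|\le3C/q,\qquad|d_0|\le3C/q'.$$
By Lemma \ref{count}, one arc accounts for $\ll N^{o(1)}AC/(qq')$ matrices. Since $q+q'>U$, the sum of $1/(qq')$ over the arcs with $\min(q,q')<U/L$ is $\ll\sum_{q<U/L}q\cdot(qU)^{-1}\ll1/L$. We discard these arcs. Then $\gamma_0$ satisfies all the conditions defining $\cG$ except possibly the last. By Lemma \ref{count} that condition fails for $\ll N^{o(1)}(A_0+C_0+A_0C_0/N)$ matrices $\gamma_0$, and each of them accounts for $\cO(U^2)$ terms. This proves the formula.

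The condition $\gamma_0\phi\in\cB$ consists of nine inequalities which are affine-linear in
$$(a_0,b_0,c_0,d_0,a_0c_0,a_0d_0,b_0c_0,b_0d_0)\in\R^8.$$
An arrangement of $9|\cD|$ hyperplanes in $\R^8$ has $\cO(|\cD|^8)$ faces, which gives the last claim.
\end{proof}

\noindent
We will apply the next lemma to curves whose degree is large in terms of $\log N/\log U$. It is therefore essential that the exponent does not depend on the degree.

\begin{lemma}\label{curves}
A curve in $\A^2$ of degree $\cO(1)$ contains $\cO(U^{3/2})$ points of $\cD$.
\end{lemma}
\begin{proof}
We may take the curve to be irreducible. Let $\cC$ be its closure in $\PP^1\times\PP^1$. The coordinates $\xi,\zeta$ are the two columns of $\phi$ viewed projectively, so left multiplication $\phi\mapsto g\phi$ acts on both by the same M\"obius transformation. Let $H\subset\SL_2(\overline\F_N)$ be the stabilizer of $\cC$ for this action. It is defined by equations of degree $\cO(1)$, so it either has order $\cO(1)$ or has positive dimension.

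Suppose that $H$ is finite, and put $S=|\cC\cap\cD|$. Cut $[0,2]$ into $\cO(U^{3/2})$ intervals of length at most $U^{-3/2}$. By Cauchy--Schwarz, there are $\gg S^2U^{-3/2}$ pairs $\phi_1,\phi_2\in\cC\cap\cD$ whose fractions $p/q$ lie in a common interval. The arcs of $\cD$ have length at most $L^2/U^2\le U^{-3/2}$, so all four fractions of such a pair are within $\cO(U^{-3/2})$ of each other. Each entry of $g=\phi_2\phi_1^{-1}$ is, up to sign, the determinant of a row of $\phi_1$ and a row of $\phi_2$. It is therefore $\cO(U^{1/2})$. This leaves $\cO(U^{3/2})$ possible $g\in\SL_2(\Z)$, and they are distinct mod $N$. Each $g\in H$ arises from at most $S$ pairs. If $g\notin H$ then $\phi_1\in\cC\cap g^{-1}\cC$, which has $\cO(1)$ points by B\'ezout's theorem. Thus $S^2U^{-3/2}\ll S+U^{3/2}$, and $S\ll U^{3/2}$.

Suppose instead that $H$ has positive dimension. Then it contains a conjugate of the diagonal torus or of the upper unipotent group. The irreducible curves invariant under these two groups are of the form $\xi=\lambda\zeta$, $\xi=\zeta+\lambda$, or coordinate lines. So $\cC$ lies on a curve of bidegree $(1,1)$. Hence the vectors $(pq,pq',p'q,p'q')$, for $\phi\in\cC\cap\cD$, lie in a hyperplane mod $N$. Their $4\times4$ minors are multiples of $N$ of size $\cO(U^8)$, so they vanish. There is thus a nonzero integer matrix $\mathbf M$, with entries $\cO(U^6)$, such that
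$$(q,q')\,\mathbf M\,(p,p')^T=0\qquad\text{for all }\phi\in\cC\cap\cD.$$
If $\det\mathbf M=0$, this fixes one of the columns of $\phi$ and leaves $\cO(U)$ choices for the other. If $\det\mathbf M\ne0$, then $(q,q')\mathbf M=\lambda(p',-p)$ for an integer $\lambda$ dividing $\det\mathbf M$, and so $(q,q')\mathbf M(q,q')^T=\lambda$. For each of the $\cO(U^{1/2})$ values of $\lambda$, this equation has $\cO(U)$ solutions $(q,q')$, and each solution determines $\phi$.
\end{proof}

\begin{corollary}\label{SZ}
A variety $V\subset(\A^2)^s$ of codimension at least $m$ and degree $\cO(1)$ contains $\cO(U^{2s-m/2})$ points of $\cD^s$.
\end{corollary}
\begin{proof}
We use induction on $s$, projecting to the last factor. Put $V_0=\A^2$. For $j\ge1$, let $V_j\subset\A^2$ be the closure of the set of points over which the fibre of $V$ is nonempty and has codimension at most $m-j$. Then $V_j$ has codimension at least $j$ and degree $\cO(1)$. So $V_3$ is empty, and Lemma \ref{curves} gives $|V_j\cap\cD|\ll U^{2-j/2}$ for $j\le2$. Over a point of $V_j\setminus V_{j+1}$ the fibre has codimension at least $m-j$, and therefore contains $\ll U^{2(s-1)-(m-j)/2}$ points of $\cD^{s-1}$.
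\end{proof}

\section{Sums of products}
\noindent
Let $\Aff$ be the group of maps $w\mapsto\alpha w+\beta$ with $\alpha\ne0$. Estimates like the next one are proved in \cite{FKMS} for non-solvable monodromy groups. We give a direct proof for all non-exceptional sheaves. Its second case is a form of Katz's Goursat--Kolchin--Ribet argument \cite[\S1.8]{Kat}.

\begin{lemma}\label{degenerate}
Let $K$ be admissible, and let $\F/\F_N$ be an extension with $Q$ elements. For $\mathbf g\in\Aff(\F)^{2m}$ put
$$T(\mathbf g)\coloneqq\sum_{w\in\F}\ \prod_{j=1}^{2m}K(g_jw)^{(j)}.$$
Then $\sum_{\mathbf g}|T(\mathbf g)|^{4m}\ll Q^{6m}$.
\end{lemma}
\begin{proof}
Let $\cF_j$ be $g_j^*\cF$ for odd $j$ and $g_j^*\cF^\vee$ for even $j$. Call $\mathbf g$ \emph{degenerate} if $\bigotimes_j\cF_j$ has nonzero geometric invariants. We always have $T(\mathbf g)\ll Q$, and $T(\mathbf g)\ll Q^{1/2}$ unless $\mathbf g$ is degenerate. So it suffices to show that there are $\cO(Q^{2m})$ degenerate tuples.

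\medskip\noindent
\emph{Case 1: $\cF$ has two distinct singularities $s_1,s_2\in\A^1(\overline\F_N)$.}
If $\mathbf g$ is degenerate, the irreducible sheaf $\cF_j^\vee$ is a constituent of the tensor product of the others. So for each of the $4m$ pairs $(i,j)$, the point $g_j^{-1}s_i$ is a singularity of some $\cF_{j'}$ with $j'\ne j$. Reversing the order of the indices if necessary, we may suppose that $j'<j$ for at least $2m$ pairs. Choose $g_1,g_2,\dots$ in turn. Each of these pairs confines $g_j^{-1}s_i$ to $\cO(1)$ values. One such condition leaves $\cO(Q)$ choices of $g_j$, and two leave $\cO(1)$. The total is $\cO(Q^{4m-2m})$.

\medskip\noindent
\emph{Case 2: the geometric monodromy group of $\cF$ is infinite.}
Its Lie algebra $\fg\subset\cF\otimes\cF^\vee$ is nonzero and semisimple. Each geometrically irreducible constituent $\cA$ of $\fg$ is an ideal. So $\cA$ has rank at least $3$, and it is a pure sheaf of weight $0$ over a finite extension of $\F_N$.

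We claim that the group $S=\{g\in\Aff(\overline\F_N):g^*\cA\cong\cA\text{ geometrically}\}$ has order $\cO(1)$. It is the locus where $H^2_c(g^*\cA\otimes\cA^\vee)\ne0$, so it is the support of a sheaf of complexity $\cO(1)$. A constructible subgroup is closed, so $S$ is a closed subgroup of degree $\cO(1)$. If it were infinite, it would contain the group of translations or the stabilizer of a point. Geometrically isomorphic irreducible sheaves of weight $0$ have trace functions that agree up to a factor of modulus $1$. So over every extension of a suitable finite field, the trace function of $\cA$ would have constant modulus away from one point. By Deligne's theorem its mean square tends to $1$, so this constant would tend to $1$. But the trace at a fixed lisse point tends to the rank along a suitable sequence of extensions. This contradiction proves the claim.

Let $\fg_j$ and $\fh\subset\bigoplus_j\fg_j$ be the Lie algebras of the geometric monodromy groups of $\cF_j$ and $\bigoplus_j\cF_j$. Then $\fh$ is semisimple and surjects onto each $\fg_j$. By irreducibility, $\fg_j$ annihilates no nonzero vector of $\cF_j$. Hence, if $\mathbf g$ is degenerate, $\fh$ contains none of the summands $\fg_j$. So for each $j$, some simple ideal of $\fh$ maps injectively both to $\fg_j$ and to some $\fg_{j'}$ with $j'\ne j$. The sum of its conjugates under monodromy gives an isomorphism $g_j^*\cA\cong g_{j'}^*\cA'$, for constituents $\cA,\cA'$ of $\fg$. By the claim, $g_j$ and $g_{j'}$ determine each other in $\cO(1)$ ways. The graph with edges $\{j,j'\}$ has at most $m$ components, so there are $\cO(Q^{2m})$ degenerate tuples.

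\medskip\noindent
\emph{Case 3: the geometric monodromy group $\Gamma$ is finite, and $\cF$ has at most one finite singularity.}
After a translation, $\cF$ is lisse on $\mathbb G_m$. By Jordan's theorem $\Gamma$ has an abelian normal subgroup of index $\cO(1)$. Since $N$ is large, the Sylow $N$-subgroup of $\Gamma$ is abelian and normal. The quotient by it is a prime-to-$N$ quotient of the geometric fundamental group of $\mathbb G_m$, and so is cyclic. By Clifford theory, $\cF$ is geometrically induced from a rank one sheaf along $z\mapsto x=z^e$, where $e$ is the rank of $\cF$. That sheaf has Swan conductors $\cO(1)$, smaller than $N$. It is therefore a Kummer sheaf tensored with the Artin--Schreier sheaf of a Laurent polynomial $P(z)$ whose exponents are $\cO(1)$.

If $P$ were a polynomial in $z^e$, then $\cF$ would be the Artin--Schreier sheaf of a polynomial tensored with an irreducible tame sheaf on $\mathbb G_m$. It would then be exceptional. So $P(x^{1/e})$ contains a monomial $x^\lambda$ with $\lambda\notin\Z_{\ge0}$.

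Write $g_jw=\alpha_j(w-w_j)$, and pass to the cover of the line obtained by adjoining all the $(w-w_j)^{1/e}$. There $\bigotimes_j\cF_j$ splits into rank one sheaves. Each is a tame sheaf tensored with the Artin--Schreier sheaf of
$$\sum_j(-1)^{j-1}P\big(\alpha_j^{1/e}(w-w_j)^{1/e}\big),$$
for some choice of the roots $\alpha_j^{1/e}$. These functions have poles of order less than $N$, so if $\mathbf g$ is degenerate one of them is constant. The functions $(w-w_0)^\mu$, with $w_0\in\F$ and $\mu\in\frac1e\Z\setminus\Z_{\ge0}$, are linearly independent modulo polynomials, by Kummer theory and partial fractions. Hence
$$\sum_{j:\ w_j=w_0}(-1)^j\alpha_j^\lambda=0\qquad\text{for every }w_0.$$
A group of $s$ indices with a common $w_j$ therefore allows $\cO(Q\cdot Q^{s-1})$ choices. The product over the groups is $\cO(Q^{2m})$.
\end{proof}

\begin{definition}
Let $\chi,\psi$ be nontrivial characters and let $K$ be admissible. A \emph{kernel} is one of the following functions $f(\omega,z)$, with $\omega\in\Omega$.
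\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{c|c|c|c|l}
&$\Omega$&$\omega$&$z$&$f(\omega,z)$\\\hline
(a)&$\F_N$&$x$&$h$&$\psi(x+h)$\\
(b)&$\F_N^2$&$(x,y)$&$h$&$K(x+hy)$, or $0$ if $y=0$\\
(c)&$\F_N$&$x$&$(\xi,\zeta)$&$\psi(x-\zeta)\chi(x-\xi)$\\
(d)&$\F_N^2$&$(x,y)$&$(\xi,\zeta)$&$\chi(x-\xi)\chi(y-\zeta)$\\
(e)&$\F_N^2$&$(x,y)$&$(\xi,\zeta)$&$K\!\left(k\frac{(x-\xi)(y-\zeta)}{(x-y)(\zeta-\xi)}\right)$, or $0$ if $x=y$ or $\xi=\zeta$
\end{tabular}
\end{center}
For $\mathbf z=(z_1,\dots,z_{2r})$ put $\Sigma(\mathbf z)\coloneqq\sum_{\omega\in\Omega}\prod_{i=1}^{2r}f(\omega,z_i)^{(i)}$.
\end{definition}

\begin{lemma}\label{generic}
Let $r$ be even. For every kernel, $\Sigma(\mathbf z)\ll|\Omega|^{1/2}$ for all $\mathbf z$ outside a variety of codimension at least $r/2$ and degree $\cO(1)$.
\end{lemma}
\begin{proof}
For (a), Weil's bound applies unless every $h_i$ is repeated. For (c), it applies unless every $\zeta_i$ equals another coordinate of $\mathbf z$. For (d), the sum factors, and Weil's bound applies to both factors unless every $\xi_i$ is repeated or every $\zeta_i$ is repeated. Each excluded set is a union of $\cO(1)$ linear spaces of codimension at least $r$.

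For (b) and (e), $\Sigma$ is the trace function of the compactly supported pushforward of a tensor product of pullbacks of $\cF$ and $\cF^\vee$, extended by zero. This complex is mixed of integral weights and has complexity $\cO(1)$. We check the hypothesis of Lemma \ref{strat} with $m=r/2$. Over a field with $Q$ elements, expanding both sides shows that
\begin{equation}\label{swap}
\sum_{\mathbf z}|\Sigma(\mathbf z)|^{2m}=\sum_{\omega_1,\dots,\omega_{2m}}\bigg|\sum_z\prod_{j=1}^{2m}f(\omega_j,z)^{(j)}\bigg|^{4m}.
\end{equation}
For (b), this is $\ll Q^{6m}$ by Lemma \ref{degenerate}. Since $\mathbf z\in\A^{4m}$, this is the required bound.

For (e), fix $\zeta$. The kernel vanishes if $\zeta\in\{x,y\}$, because $K(0)=K(-k)=0$. For distinct $x,y,\zeta$, the substitution $w=1/(\zeta-\xi)$ turns the argument of $K$ into
$$\alpha w+\beta,\qquad\beta=k\,\frac{y-\zeta}{x-y},\qquad\alpha=\beta(x-\zeta).$$
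Here $\alpha\beta(\beta+k)\ne0$, and $(\alpha,\beta)$ determines $(x,y)$. So the nonzero sums over $\xi$ on the right of \eqref{swap} equal $T(\mathbf g)+\cO(1)$, where $\mathbf g$ depends injectively on $(\omega_j)_j$. H\"older's inequality in $\zeta$ and Lemma \ref{degenerate} now bound \eqref{swap} by $\cO(Q^{4m}\cdot Q^{6m})$. Since $\mathbf z\in\A^{8m}$, this is again the required bound.
\end{proof}

\begin{proposition}\label{holder}
Let $f$ be a kernel. For (a) and (b), let $\cZ=\{1,\dots,R\}$ with $R<N$. For (c), (d) and (e), let $\cZ=\cD$ and $R=U^2$. Let $r$ be a fixed even integer with $R^r\ge N^8$. Let $\cG$ be a set of size $\cO(G)$, and let $\pi:\cG\to\Omega$ be a map with
$$\#\{(g,g')\in\cG^2:\pi(g)=\pi(g')\}\ll\Delta\,G^2|\Omega|^{-1/2}.$$
For $g\in\cG$ let $\cZ(g)\subset\cZ$, and suppose that $\cO(W)$ different sets $\cZ(g)$ occur. Then for any coefficients with $|\theta(z)|\le1$,
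$$\sum_{g\in\cG}\bigg|\sum_{z\in\cZ(g)}\theta(z)f(\pi(g),z)\bigg|\ll GR\,(W\Delta)^{1/(2r)}.$$
\end{proposition}
\begin{proof}
The variety in Lemma \ref{generic} contains $\cO(R^{2r-r/8})$ points of $\cZ^{2r}$. This follows from the Schwartz--Zippel lemma for (a) and (b), and from Corollary \ref{SZ} otherwise. Therefore
$$\sum_{\mathbf z\in\cZ^{2r}}|\Sigma(\mathbf z)|\ll R^{2r}\big(|\Omega|^{1/2}+|\Omega|R^{-r/8}\big)\ll R^{2r}|\Omega|^{1/2}.$$
Let $F(\omega)$ be the maximum of $|\sum_{z\in\cZ'}\theta(z)f(\omega,z)|$ over the sets $\cZ'=\cZ(g)$ which occur. Bounding the maximum of the $2r$-th powers by their sum and expanding gives $\sum_\omega F(\omega)^{2r}\ll WR^{2r}|\Omega|^{1/2}$. Put $n(\omega)=|\pi^{-1}(\omega)|$. The sum in the proposition is at most
$$\sum_\omega n(\omega)F(\omega)\le\Big(\sum_\omega n(\omega)\Big)^{1-\frac1r}\Big(\sum_\omega n(\omega)^2\Big)^{\frac1{2r}}\Big(\sum_\omega F(\omega)^{2r}\Big)^{\frac1{2r}},$$
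and the result follows.
\end{proof}

\section{Cancellation in blocks}\label{sec:blocks}
\noindent
Let $\cB$ be a block of size $Z$, and fix $0<\eta\le\frac1{10}$. Let $\chi,\psi$ be nontrivial characters, let $K$ be admissible, and let $|\theta(c,d)|\le1$. The first two propositions treat blocks whose rows have different lengths. The third treats blocks whose columns have nearly the same length.

\begin{proposition}\label{rows2}
If $A/C\ge N^\eta$ and $AB\ge N^{1+\eta}$, then
$$\sum_{\gamma\in\cB}\theta(c,d)K(bc)\ll ZN^{-\delta}.$$
\end{proposition}

\begin{proposition}\label{rows1}
If $A/C\ge N^\eta$, $Z\ge N^{1/2+\eta}$ and $N^{1/2+\eta}\le AC\le ZN^{1/2-\eta}$, then
$$\sum_{\gamma\in\cB}\theta(c,d)\psi(a)\ll ZN^{-\delta}.$$
\end{proposition}

\begin{proposition}\label{balanced}
There is $\kappa=\kappa(\eta)\in(0,\eta)$ with the following property. Suppose that $1\le A/B\le N^\kappa$, that $A,C\ge N^\eta$, and that one of the following holds:
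\begin{enumerate}
\item[(i)] $t(\gamma)=\psi(a)\chi(b)$, with $Z\ge N^{1/2+\eta}$ and $N^{1/2+\eta}\le AB\le ZN^{1/2-\eta}$;
\item[(ii)] $t(\gamma)$ is $K(bc)$, $\chi(bc)$ or $\chi(ad)$, with $Z\ge N^{1+\eta}$ and $N^{-\kappa}\le A/C\le N^\kappa$.
\end{enumerate}
Then $\sum_{\gamma\in\cB}t(\gamma)\ll ZN^{-\delta}$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{rows2}]
Put $Y=A/C$, so that $ZY=AB$ and $CDY\asymp Z$. Since $(c,d)$ divides $k$, the top rows in $\cB$ above a given bottom row form at most $|k|$ progressions with step $(c,d)$, each of length $\cO(Y)$. So $\cB$ is a union of $\cO(CD)$ such progressions, and $|\cB|\ll Z$. Adding $s\ge0$ times the bottom row to the top row in the summand changes the sum by $\cO(CDs)$.

Put $R=\lceil N^{\eta/4}\rceil$ and $J=Y/R^2$. We average over $s=jh$, with $1\le h\le R$, $1\le j\le J$ and $N\nmid j$. This bounds the sum by
$$\ll\frac ZR+\frac1{JR}\sum_{\gamma\in\cB}\sum_j\bigg|\sum_{h\le R}K(bc+h\,cdj)\bigg|.$$
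The terms with $N\mid cd$ vanish, since $K(0)=K(-k)=0$. Let $\cG$ be the set of remaining pairs $(\gamma,j)$, put $G=ZJ$, and let $\pi(\gamma,j)=(bc,cdj)\in\F_N^2$.

The integer $cdj$ is $\cO(Z)$, so its residue class determines $c,d,j$ in $\ll N^{o(1)}(1+Z/N)$ ways. The residue of $bc$ then leaves $\cO(1+Y/N)$ top rows. We have $ZY\ge N^{1+\eta}$ and $Z\gg Y\ge N^\eta$, so the fibres of $\pi$ have size
$$\ll N^{o(1)}(1+Z/N)(1+Y/N)\ll ZYN^{-1-\eta+o(1)}\ll GN^{-1-\eta/3}.$$
Now apply Proposition \ref{holder} to kernel (b), with $W=1$ and $\Delta=N^{-\eta/3}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rows1}]
We discard the matrices with $N\mid c$ and shift as above, now with $s=h\le R=\lceil N^{\eta/2}\rceil$. The sum is
$$\ll ZN^{-\delta}+\frac1R\sum_{\gamma\in\cB,\ N\nmid c}\bigg|\sum_{h\le R}\psi(a\bar c+h)\bigg|.$$
Put $\pi(\gamma)=a\bar c$, and fix $\gamma$. If $\pi(\gamma')=\pi(\gamma)$, then $a'c-ac'$ is one of $\cO(1+AC/N)$ multiples of $N$. Each multiple allows $\cO(1)$ columns $(a',c')$, since $(a,c)$ divides $k$. Each column has $\cO(1+B/A)$ completions in $\cB$. So the fibres of $\pi$ have size
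\begin{equation}\label{fibre}
\ll\Big(1+\frac{AC}N\Big)\Big(1+\frac Z{AC}\Big)\ll ZN^{-1/2-\eta}.
\end{equation}
Now apply Proposition \ref{holder} to kernel (a), with $G=Z$, $W=1$ and $\Delta=N^{-\eta}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{balanced}]
Let $r$ be the least even integer with $r\ge400/\eta$, and set
$$U=\lceil N^{\eta/100}\rceil,\qquad\kappa=\frac\eta{24r},\qquad\rho=N^\kappa,\qquad L=\rho^2.$$
These satisfy the requirements of Definition \ref{Ddef}, and $U^{2r}\ge N^8$. We apply Lemma \ref{factor}. Since $Z\le AC\le\rho Z$, its error term is $\ll N^{o(1)}Z/\rho$. By Lemma \ref{count}, the number $G=\max(|\cG|,A_0C_0)$ satisfies
\begin{equation}\label{Gsize}
Z\le GU^2\ll N^{o(1)}\rho^5Z.
\end{equation}

For $\gamma_0\in\cG$ put $x=a_0/b_0$ and $y=c_0/d_0$ in $\F_N$. Modulo $N$ we have
$$\gamma_0\phi=\begin{pmatrix}b_0q(x-\zeta)&b_0p(x-\xi)\\d_0q(y-\zeta)&d_0p(y-\xi)\end{pmatrix},\qquad b_0d_0=\frac k{x-y},\qquad pq=\frac1{\zeta-\xi}.$$
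So, up to factors of modulus $1$ depending on $\gamma_0$ alone or on $\phi$ alone, $t(\gamma_0\phi)$ equals $f(\pi(\gamma_0),\phi)$ for a kernel $f$. In case (i) this is kernel (c), with $\pi(\gamma_0)=x$. In case (ii) it is kernel (e) or (d), with $\pi(\gamma_0)=(x,y)$, or $(y,x)$ when $t=\chi(ad)$. Let $E$ be the number of pairs in $\cG^2$ with the same image under $\pi$.

In case (i), every top row in $\cG$ has length $\gg A_0/L$. Fix $\gamma_0$, and suppose that $\pi(\gamma_0')=\pi(\gamma_0)$. The quantity $a_0'b_0-a_0b_0'$ takes $\cO(1+A_0^2/N)$ values. Each value allows $\cO(L)$ top rows, and each top row has $\cO(1+LC/A)$ completions. As in \eqref{fibre}, the fibres of $\pi$ therefore have size
$$\ll\rho^5\Big(1+\frac{AB}N\Big)\Big(1+\frac Z{AB}\Big)\ll\rho^5ZN^{-1/2-\eta}.$$
In case (ii), we apply Lemma \ref{pairs} with $M=\max(A_0,C_0)$, so that $M^2\le\rho G$. It gives
$$E\ll N^{o(1)}\rho^2(G+G^2N^{-2}).$$
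In both cases \eqref{Gsize} shows that $E\ll\Delta G^2|\Omega|^{-1/2}$, with $\Delta=\rho^5U^2N^{-\eta}$.

By Lemma \ref{factor} we may take $W=U^{16}$, and then $W\Delta\ll N^{-\eta/2}$. Proposition \ref{holder} and \eqref{Gsize} now give
\[\sum_{\gamma_0\in\cG}\ \sum_{\phi\in\cD(\gamma_0)}t(\gamma_0\phi)\ll GU^2N^{-\eta/(4r)}=GU^2\rho^{-6}\ll N^{o(1)}Z/\rho.\qedhere\]
\end{proof}

\section{Partial sum asymptotics}\label{sec:final}
\noindent
We may assume that $\eps\le\frac1{10}$. Put $\eta=\eps/4$, let $\kappa=\kappa(\eta)$ be as in Proposition \ref{balanced}, and write $\nu=|\Re(u)|+|\Re(v)|$. The terms with $n+k\le0$ contribute $\cO(1)$. Writing $n=bc$ and $n+k=ad$ in the others, the sums in both theorems take the form
\begin{equation}\label{opened}
\sum_{\substack{a,b,c,d\ge1\\ad-bc=k,\ bc\le X}}a^{2v}b^{u-v}c^{-u-v}\,t(\gamma),
\end{equation}
with $t(\gamma)=\psi(a)\chi(b)$ or $t(\gamma)=K(bc)$. The weight equals $(b^2/n)^u(a^2/n)^v$, which is $\cO(X^\nu)$.

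We cut \eqref{opened} into $\cO(\log^4N)$ blocks, with $A,B,C,D$ powers of $2$. By partial summation in $a,b,c$, each contributes $\ll X^\nu|\sum_{\gamma\in\cB}t(\gamma)|$ for some block $\cB$ with the same $A,B,C,D$. Blocks with $Z\le XN^{-\eta}$ are negligible by the trivial bound. For any other block it suffices to prove
\begin{equation}\label{goal}
\sum_{\gamma\in\cB}t(\gamma)\ll ZN^{-\delta}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm2}]
Here $Z\ge N^{1+3\eta}$. Changing $K$ on $\cO(1)$ residue classes changes \eqref{opened} by $\ll X^{1+\nu}N^{-1+o(1)}$. So we may assume that $K$ is admissible or is a character $\chi$. Interchanging the rows or the columns replaces $k$ by $-k$. It replaces an admissible $K$ by the admissible function $K(\cdot-k)$, and it interchanges $\chi(bc)$ and $\chi(ad)$.

Let $Y$ be the largest ratio of two of $A,B,C,D$ in a common row or column. If $Y\le N^\kappa$, we arrange that $A\ge B$, and Proposition \ref{balanced}(ii) gives \eqref{goal}.

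If $Y>N^\kappa$, we arrange that $A/C\asymp Y$. For admissible $K$, Proposition \ref{rows2} applies with $\kappa/2$ in place of $\eta$. For $K=\chi$ we also arrange, by interchanging the columns, that $t(\gamma)=\chi(a)\chi(d)$. If $Y>N^{1/3}$, we apply Burgess's bound to each of the $\cO(CD)$ progressions which make up $\cB$. If $Y\le N^{1/3}$, then $ZN^{-1/3}\ll AC\ll ZN^{1/3}$, and Proposition \ref{rows1} applies with $\kappa/2$ in place of $\eta$.
\end{proof}

\noindent
The main term of Theorem \ref{thm1} comes from the following series.

\begin{lemma}\label{series}
Assume the hypotheses of Theorem \ref{thm1}. For $A,B$ powers of $2$, put
$$\mathfrak S(A,B)\coloneqq\sum_{\substack{A\le a<2A,\ B\le b<2B\\(a,b)\mid k}}\frac{\psi(a)\chi(b)\,(a,b)}{a^{1-2v}b^{1-2u}}.$$
Then
$$\sum_{AB\le XN^{-\eta}}\mathfrak S(A,B)=\frac{L(1-2u,\chi)L(1-2v,\psi)}{L(2-2u-2v,\chi\psi)}\sigma_{-1+2u+2v}(k,\chi\psi)+\cO\!\left(X^{\nu+\Re(u+v)}N^{-\delta}\right).$$
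\end{lemma}
\begin{proof}
Write $(a,b)\mathbf 1_{(a,b)\mid k}=\sum_{l\mid(a,b)}\beta(l)$, where $\beta(l)=\sum_{g\mid(l,k)}g\,\mu(l/g)\ll1$. Let $M=\max(A,B)$. Applying the P\'olya--Vinogradov bound to the longer variable, for each $l$, gives
\begin{equation}\label{PV}
\mathfrak S(A,B)\ll A^{2\Re(v)}B^{2\Re(u)}\,\frac{N^{1/2}\log N\log2M}M.
\end{equation}
So $\sum_{A,B}\mathfrak S(A,B)$ converges locally uniformly in the region $\max(\Re(u),0)+\max(\Re(v),0)<\frac12$. For $\Re(u),\Re(v)<0$ it equals
$$L(1-2u,\chi)L(1-2v,\psi)\sum_{l\ge1}\frac{\beta(l)\chi\psi(l)}{l^{2-2u-2v}},$$
which is the stated main term. By analytic continuation the same holds throughout the region.

It remains to bound the terms with $AB>XN^{-\eta}$. These have $M\ge N^{1/4+\eta}$. Using Burgess's bound for $l\le N^{\eta/2}$ and the trivial bound for larger $l$, we obtain
\begin{equation}\label{Bu}
\mathfrak S(A,B)\ll A^{2\Re(v)}B^{2\Re(u)}N^{-\delta}.
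\end{equation}
Moreover,
$$A^{2\Re(v)}B^{2\Re(u)}\le X^{\nu+\Re(u+v)}\max(1,M/X)^{2\nu}.$$
We use \eqref{Bu} for the $\cO(\log^2N)$ terms with $M\le X$. For $M>X$ we use \eqref{PV}, together with $2\nu<1$ and $N^{1/2}/X\le N^{-\eps}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
First consider the part of \eqref{opened} with $AB\le XN^{-\eta}$, summed over all $c,d$. The conditions $b\mid n$ and $a\mid n+k$ are incompatible unless $(a,b)\mid k$. In that case they define one residue class modulo $ab/(a,b)$. Every $n$ which occurs is $\gg\max(a,b)$, and the weight $(b^2/n)^u(a^2/n)^v$ is $\cO(X^\nu)$ throughout the range $\max(a,b)\ll n\le X$. By partial summation, the pair $a,b$ contributes
$$\frac{\psi(a)\chi(b)\,(a,b)}{a^{1-2v}b^{1-2u}}\cdot\frac{X^{1-u-v}}{1-u-v}+\cO(X^\nu\log X).$$
There are $\ll XN^{-\eta}\log X$ such pairs. So by Lemma \ref{series}, this part equals the right hand side of Theorem \ref{thm1}.

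It remains to prove \eqref{goal} for $t(\gamma)=\psi(a)\chi(b)$ when both $AB$ and $Z$ exceed $XN^{-\eta}\ge N^{1/2+3\eta}$.

Suppose that $AB\ge N^\eta\max(N,Z)$. Then $A/C=AB/Z\ge N^\eta$. For $N\nmid cd$ we have
$$\psi(a)\chi(b)=\bar\chi(c)\bar\psi(d)K(bc),\qquad K(n)\coloneqq\chi(n)\psi(n+k).$$
The sheaf of $K$ has two finite singularities, so $K$ is admissible. Proposition \ref{rows2} gives \eqref{goal}.

Suppose instead that $AB<N^\eta\max(N,Z)$. Then $AB\le ZN^{1/2-2\eta}$. Interchanging the columns interchanges $\chi$ and $\psi$, so we may assume that $A\ge B$. If $A/B>N^\kappa$, we apply Proposition \ref{rows1} to the transposed block, with $\kappa$ in place of $\eta$. If $A/B\le N^\kappa$, we note that
$$A\ge(AB)^{1/2}\ge N^{1/4}\qquad\text{and}\qquad C=Z/B\ge Z(AB)^{-1/2}\gg N^{2\eta},$$
and apply Proposition \ref{balanced}(i). This proves \eqref{goal} in every case.
\end{proof}

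\end{document}
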